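\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
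\newcommand{\sExt}{\underline{\mathrm{Ext}}}

\title{The integral Hodge conjecture for cubic sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that every integral Hodge class on a smooth complex cubic hypersurface $X$ of dimension $6$ is algebraic. An inversion formula on the variety of planes of $X$ shows that, up to linear sections, three times any algebraic class of degree $6$ is the class of a scroll in planes. Classes of scrolls are then represented by semiregular vector bundles, so that they stay algebraic along their Hodge loci. Finally, chains of Hodge loci reduce the conjecture to the class of a linear space. As applications, rational cubics are dense among the cubic sixfolds containing a $\PP^3$, and cubics with universally trivial $\CH_0$ group are dense among all cubic sixfolds.
\end{abstract}
\maketitle

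\section*{Introduction}

Let $X\subset\PP^7_\C$ be a smooth cubic hypersurface and $h$ its hyperplane class. Let $F$ be the scheme of planes contained in $X$ and $P\subset F\times X$ the universal plane, with projections
$$p:P\to F,\qquad q:P\to X.$$
The cylinder map $P_*=q_*p^*:\CH_1(F)\to H^6(X,\Z)$ sends a curve to the class of the scroll swept out by its planes. We write $\Sc(X)\subset H^6(X,\Z)$ for the subgroup generated by $h^3$ and the image of $P_*$.

Outside degree $6$, the integral cohomology of $X$ is generated by $1,h,h^2$ and the classes of a plane, a line and a point. In degree $6$ the nonzero Hodge numbers are $h^{4,2}=h^{2,4}=8$ and $h^{3,3}=71$. By a \emph{Hodge class} we mean an integral class of type $(3,3)$, and we call it \emph{algebraic} if it is the class of a cycle with integer coefficients. That some multiple of a Hodge class $\alpha$ is algebraic is well known; it follows for instance from \cite{ELV}. One can see it directly: $p_*q^*\alpha$ has type $(1,1)$, and by cutting it down to a $1$-cycle and applying $P_*$ one recovers a multiple of $\alpha$ modulo $h^3$. Carried out over $\Z$, this argument gives the multiple $12\alpha$ (Corollary \ref{cor_scroll}). Our aim is to remove this factor.

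\begin{theorem}\label{thm_main}
Every smooth cubic hypersurface $X\subset\PP^7_\C$ satisfies the integral Hodge conjecture.
\end{theorem}

For cubic fourfolds the corresponding statement is a theorem of Voisin \cite{Voi07}, proved by means of families of curves with rationally connected Abel--Jacobi fibers. The later proofs (\cite{MO}, \cite{BLMNPS}, \cite{Per22}) use hyper-K\"ahler manifolds or Calabi--Yau categories of dimension two, where simple objects are automatically unobstructed. The category attached to a cubic sixfold is not of this kind. For the Fermat cubic sixfold, the theorem follows from the work of Degtyarev and Shimada \cite{DS}.

The first section compares algebraic classes with classes of scrolls. We obtain the following:

\begin{theorem}\label{thm_intro_scroll}
If $\alpha\in H^6(X,\Z)$ is algebraic, then $3\alpha\in\Sc(X)$. If $X$ carries a Hodge class of degree prime to $3$, then $4\alpha\in\Sc(X)$ for every Hodge class $\alpha$.
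\end{theorem}

The first assertion comes from an inversion formula which is not linear in the cycle and has an odd coefficient. For the variety of lines of a cubic, formulas with these two features were obtained, using secant lines, by Shen \cite{Shen} for curves and by Mboro \cite{Mbo} for smooth subvarieties of any dimension.

The second section is the core of the paper. It contains the following result, in which semiregularity is meant in the sense of Buchweitz and Flenner \cite{BF}.

\begin{theorem}\label{thm_semireg}
For every $\alpha\in\Sc(X)$ there is a semiregular vector bundle $\cE$ on $X$ with $\ch_3(\cE)-\alpha\in\Q h^3$.
\end{theorem}

No generality assumption is made on $X$ or on the scroll. The bundle is an extension, in the category of matrix factorizations, of the scroll and of finitely many general planes. What is special to dimension $6$ is that the obstruction space is dual to the space of endomorphisms of degree one, which such extensions can reduce to the linear forms.

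In the last section we deduce that algebraicity is constant along Hodge loci and depends only on the class modulo $4$. Since the Hodge loci of congruent classes are dense and meet each other, Theorem \ref{thm_main} follows.

\begin{remark}
The density argument is Green's (see \cite{CHM}); Voisin \cite{Voi06} applied it to the integral Hodge conjecture for threefolds. The scheme of moving to a point where a class modulo $m$ lifts to a Hodge class, killing the obstructions there by modifications, and deforming back, appears in de Jong's solution of the period-index problem for surfaces \cite{dJ}. Variational proofs of the integral Hodge conjecture were developed by Perry \cite{Per22}.
\end{remark}

We end with two applications to rationality questions. Density refers to the Euclidean topology.

\begin{corollary}\label{cor_rat}
Assume that $X$ contains a linear space $\Lambda\simeq\PP^3$ and carries a Hodge class having odd intersection with $h^3-[\Lambda]$. Then $X$ is rational. Such cubics are dense among the smooth cubic sixfolds containing $\Lambda$.
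\end{corollary}

\begin{corollary}\label{cor_ch0}
If $X$ carries two primitive Hodge classes with odd intersection number, then $\CH_0(X)$ is universally trivial. Such cubics are dense among all smooth cubic sixfolds.
\end{corollary}

These are analogues in dimension $6$ of results of Hassett \cite{Has} and Voisin \cite[Theorem 5.6]{Voi17} on cubic fourfolds.

\section{Inversion formula}

Let $V=\C^8$, $S=\Sym\,V^*$, and let $f\in S_3$ be an equation of $X$. For $\alpha\in H^6(X,\Q)$ we put $\deg\alpha=\langle\alpha,h^3\rangle$ and call $\alpha_0=\alpha-\frac13(\deg\alpha)h^3$ its primitive part. As $h^3$ is indivisible, two integral classes with the same primitive part differ by an element of $\Z h^3$. The primitive lattice has rank $86$ and discriminant $3$. It is even, because the Wu classes of $X$ are polynomials in $h$.

Let $\cV$ be the tautological rank $3$ quotient of $S_1\otimes\cO_F$ and $c_i=c_i(\cV)$. The scheme $F$ is the zero locus of a section of $\Sym^3\cV$ on the Grassmannian. It may be singular or of excess dimension, so we use the localized top Chern class $[F]\in\CH_5(F)$ (\cite[14.1]{Ful}). For general $X$, $F$ is smooth of dimension $5$ (\cite[Th\'eor\`eme 2.1]{DM}) and $[F]$ is its fundamental class. We prove the following:

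\begin{theorem}\label{thm_inv}
Let $\alpha\in H^6(X,\Z)$ be primitive and algebraic. There is $e\in K_0(X)$ with $\ch(e)=\alpha$, and
$$P_*\big(c_4(Rp_*q^*e)\cap[F]\big)\equiv 9\big(\langle\alpha,\alpha\rangle+5\big)\,\alpha \pmod{\Z h^3}.$$
\end{theorem}

The existence of $e$ is part of the next lemma.

\begin{lemma}\label{lem_K}
Let $\alpha\in H^6(X,\Z)$.

(i) If $\alpha$ is primitive and algebraic, then $\alpha=\ch(e)$ for some $e\in K_0(X)$.

(ii) If $\ch_3(e)-\alpha\in\Q h^3$ for some $e\in K_0(X)$, then $\alpha$ is algebraic.
\end{lemma}

\begin{proof}
(i) Write $\alpha=\sum n_i[Z_i]$. The Hilbert polynomial of $\sum n_i[\cO_{Z_i}]$ is integer valued of degree $\le2$. Subtracting a combination of the structure sheaves of a plane, a line and a point, we get a class $e$ with zero Hilbert polynomial. By Riemann--Roch, $\ch_k(e)=0$ for $k\ge4$.

(ii) We have $\CH^i(X)=\Z h^i$ for $i\le2$; for $i=2$ this follows from \cite[Theorem 1]{BS}, as $\CH_0(X)=\Z$ and $H^3(X,\Z)=0$. After subtracting structure sheaves of linear sections, $e$ is therefore a combination of sheaves supported in codimension $\ge3$. Then $\ch_3(e)$ is algebraic and has the same primitive part as $\alpha$.
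\end{proof}

Write $P^*=p_*q^*:H^k(X)\to H^{k-4}(F)$. For $w\in H^8(F,\Q)$, let $\Psi(w)$ be the primitive part of $P_*(w\cap[F])$. Thus $\langle\Psi(w),\beta\rangle=\int_{[F]}w\cdot P^*\beta$ for primitive $\beta$.

\begin{lemma}\label{lem_numbers}
(i) $\Psi$ vanishes on the product of a polynomial in the $c_i$ with an even number (possibly zero) of classes $P^*\alpha_j$, where the $\alpha_j$ are primitive.

(ii) If $\alpha$ is primitive and $a=P^*\alpha$, then
$$\Psi(ac_1^3)=432\,\alpha,\qquad\Psi(ac_1c_2)=180\,\alpha,\qquad\Psi(a^3c_1)=36\langle\alpha,\alpha\rangle\,\alpha.$$
\end{lemma}

\begin{proof}
For a polynomial $Q$ in the $c_i$, consider the multilinear form
\begin{equation}\label{eq_forms}
(\alpha_1,\dots,\alpha_k)\longmapsto\int_{[F]}P^*\alpha_1\cdots P^*\alpha_k\cdot Q
\end{equation}
on primitive cohomology. It is given by a cycle on $X^k$ which is the restriction of a cycle on the $k$-th fiber power of the universal smooth cubic. So it is flat, and we may assume $X$ general. The monodromy group is Zariski dense in the orthogonal group of the primitive cohomology (\cite{Bea}). Hence (\ref{eq_forms}) vanishes for odd $k$, which is (i).

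We now take $k=2$. On the blow-up $\widetilde{X\times X}$ of the diagonal, let $h_1,h_2$ be the two hyperplane classes and $-l$ the class of the exceptional divisor. For primitive $\alpha,\beta$, the class $\alpha\otimes\beta$ is killed by $h_1$ and $h_2$, so we compute modulo $(h_1,h_2)$. Moreover
\begin{equation}\label{eq_l6}
\int(\alpha\otimes\beta)\,l^6=-\langle\alpha,\beta\rangle.
\end{equation}
The sections of $\cO(j)$ on the universal subscheme of length $2$ form a bundle with Chern roots $jh_1\equiv0$ and $jh_2+l\equiv l$.

Consider the $\PP^5$-bundle over $\widetilde{X\times X}$ of planes of $\PP^7$ containing this subscheme, with relative hyperplane class $z$. On it, $\cV$ has roots $0,l,z$. The push-forward to $\widetilde{X\times X}$ sends $z^5$ to $1$, $z^6$ to $-l$, and the other powers of $z$ to $0$. The equation $f$ gives a section of the rank $8$ bundle of cubic forms on the plane vanishing on the subscheme. Its zero scheme has the expected dimension $9$ and is birational to $P\times_FP$. Removing $0$ and $l$ from the roots of $\Sym^3\cV$, we find that its class is
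$$36\,l^2z^3(z+l)(z+2l)(2z+l).$$
Write $(z+l)(z+2l)(2z+l)\,Q=\sum g_iz^il^{6-i}$, with $c_1=z+l$ and $c_2=zl$. By (\ref{eq_l6}), the form (\ref{eq_forms}) is $36(g_3-g_2)\langle\alpha,\beta\rangle$. For $Q=c_1^3$ we have $(g_2,g_3)=(34,46)$, and for $Q=c_1c_2$ we have $(g_2,g_3)=(9,14)$. This gives the first two formulas.

For $k=4$ and $Q=c_1$, the form (\ref{eq_forms}) is symmetric and invariant, hence equal to
$$\nu\big(\langle\alpha_1,\alpha_2\rangle\langle\alpha_3,\alpha_4\rangle+\langle\alpha_1,\alpha_3\rangle\langle\alpha_2,\alpha_4\rangle+\langle\alpha_1,\alpha_4\rangle\langle\alpha_2,\alpha_3\rangle\big)$$
for some $\nu\in\Q$. Let $(e_i)$, $(e_i^\vee)$ be dual bases of the primitive cohomology and $\theta=\sum P^*e_i\cdot P^*e_i^\vee$. Contracting the last two variables gives $\Psi(a\theta c_1)=88\nu\,\alpha$.

To compute $\theta$, we pull back $[\Delta_X]=\sum e_i\otimes e_i^\vee+\frac13\sum h^j\otimes h^{6-j}$ to $P\times_FP$ and push it to $F$. The preimage of $\Delta_X$ is the relative diagonal, with excess bundle
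$$\mathcal N=\mathrm{Ker}\big(p^*(V/\cV^*)(1)\to\cO_P(3)\big).$$
Put $s_k=p_*h^{k+2}=c_k(V/\cV^*)$, so that $s_1=c_1$ and $s_2=c_1^2-c_2$. From $c(\mathcal N)=\sum s_k(1+h)^{5-k}/(1+3h)$ we get $p_*c_4(\mathcal N)=14s_2-5s_1^2$. Hence
$$\theta=14s_2-5s_1^2-\tfrac13(2s_2+s_1^2)=8c_1^2-\tfrac{40}{3}c_2.$$
So $88\nu=8\cdot432-\frac{40}3\cdot180=1056$ and $\nu=12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_inv}]
Let $\xi=Rp_*q^*e$ and $a=P^*\alpha$. Since $h\cdot q^*\alpha=0$, the Riemann--Roch formula for the projective bundle $p$ reads
$$\ch(\xi)=a\cdot\mathrm{td}(\cV^*)=a\Big(1-\frac{c_1}2+\frac{c_1^2+c_2}{12}-\frac{c_1c_2}{24}+\cdots\Big).$$
Therefore
$$c(\xi)=\exp\Big(a+\frac{ac_1}2+\frac{a(c_1^2+c_2)}6+\frac{ac_1c_2}4+\cdots\Big).$$
The part of $c_4(\xi)$ which is odd in $a$ is $\frac14(ac_1c_2+a^3c_1)$. Lemma \ref{lem_numbers} gives $\Psi(c_4(\xi))=(45+9\langle\alpha,\alpha\rangle)\alpha$.
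\end{proof}

The following consequence contains Theorem \ref{thm_intro_scroll}.

\begin{corollary}\label{cor_scroll}
Let $\alpha$ be a Hodge class on $X$.

(i) We have $12\alpha\in\Sc(X)$.

(ii) If $X$ carries a Hodge class $\beta$ of degree prime to $3$, then $4\alpha\in\Sc(X)$.

(iii) If $\alpha$ is algebraic, then $3\alpha\in\Sc(X)$.
\end{corollary}

\begin{proof}
Cap product with $P^*\alpha=P^*\alpha_0+\frac13(\deg\alpha)c_1$ preserves the classes of integral cycles on $F$: apply the Lefschetz theorem on $(1,1)$-classes to resolutions of subvarieties of $F$. So does cap product with $\pi=P^*[\Pi]=\frac13(c_1^2-c_2)$, where $\Pi\subset X$ is a plane. By Lemma \ref{lem_numbers},
$$\Psi(P^*\alpha\cdot c_1c_2)=180\,\alpha_0,\qquad\Psi(P^*\alpha\cdot c_1\pi)=84\,\alpha_0,$$
which proves (i). Likewise
$$\Psi(P^*\alpha\cdot P^*\beta\cdot\pi)=28\big((\deg\beta)\alpha_0+(\deg\alpha)\beta_0\big).$$
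Taking first $\alpha=\beta$ and using (i), we get $4\beta\in\Sc(X)$. For any $\alpha$ we then get $28(\deg\beta)\alpha\in\Sc(X)$, and (ii) follows. Finally, Theorem \ref{thm_inv} applied to $3\alpha_0$ shows that $\Sc(X)$ contains an odd multiple of $\alpha$ when $\alpha$ is algebraic. With (i) this gives (iii).
\end{proof}

We will also need to avoid negative coefficients.

\begin{lemma}\label{lem_effective}
Every element of $\Sc(X)$ is congruent modulo $\Z h^3$ to $P_*[C]$, for a morphism $C\to F$ from a smooth projective curve, possibly disconnected.
\end{lemma}

\begin{proof}
These classes form a submonoid $\Gamma$ of $H^6(X,\Z)/\Z h^3$. We must show that $-P_*[C]\in\Gamma$ for connected $C$. The class of a $\PP^3\subset X$ lies in $\Gamma$, as it is swept out by a pencil of planes. There are only finitely many such $\PP^3$: a first order deformation is a linear syzygy between four quadrics without common zero on $\PP^3$, hence is zero.

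Let $\Pi$ be the plane given by the geometric generic point of $C$. The $3$-spaces containing $\Pi$ form a $\PP^4$. The quadrics residual to $\Pi$ in them are given by a symmetric $4\times4$ matrix of forms of positive degrees on $\PP^4$. Symmetric matrices of rank $\le2$ have codimension $3$, so the rank is $\le2$ along a subset of $\PP^4$ of dimension $\ge1$. Hence some $3$-space not contained in $X$ cuts $X$ along three planes, one of which is $\Pi$.

Over a finite cover $C'\to C$, of degree $m$ say, this gives a $\PP^3$-bundle $\mathbb B$ with a morphism $g:\mathbb B\to\PP^7$. The divisor $g^*X$ is the sum of three families of planes over $C'$ and of fibers of $\mathbb B$ contained in $X$. Its image in $X$ has class $X\cdot g_*[\mathbb B]\in\Z h^3$. So $-mP_*[C]\in\Gamma$, and we add $(m-1)P_*[C]$.
\end{proof}

\section{Semiregular bundles attached to scrolls}

This section is devoted to Theorem \ref{thm_semireg}. For a plane $\Pi\subset X$, we denote by $\widehat\Pi\subset V$ the corresponding subspace, by $K_\Pi\subset S_1$ its annihilator, and by $S_\Pi=S/(K_\Pi)$ its coordinate ring.

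\subsection{Planes in general position}
The partial derivatives of $f$ define a map $V/\widehat\Pi\to(S_\Pi)_2$. Its image $W_\Pi$ has no base point, so $3\le\dim W_\Pi\le5$.

\begin{lemma}\label{lem_good}
There is a smooth irreducible open subset $F^\circ\subset F$ of dimension $5$ such that $\dim W_\Pi=5$ for $\Pi\in F^\circ$ and $q$ is smooth on $p^{-1}(F^\circ)$. In particular, a general member of $F^\circ$ avoids any given closed subset of $X$ of dimension $\le3$, hence any given $\PP^4\subset\PP^7$.
\end{lemma}

\begin{proof}
The lines of $X$ through a point are parametrized by the intersection of a quadric and a cubic in $\PP^5$, and this contains a line (\cite[Th\'eor\`eme 2.1]{DM}). So the planes of some component of $F$ cover $X$. Let $\Pi$ be general in this component and $d=\dim W_\Pi$. The normal bundle $N_\Pi$ of $\Pi$ in $X$ is generically generated by its sections. We have
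$$N_\Pi=\cO(1)^{5-d}\oplus N',\qquad N'=\mathrm{Ker}\big(W_\Pi\otimes\cO(1)\to\cO(3)\big).$$
Three general elements of $W_\Pi$ form a regular sequence, with Gorenstein quotient of socle degree $3$. So $h^0(N')=0$ if $d=3$, while for $d\ge4$ the space $W_\Pi$ generates $(S_\Pi)_3$ and $h^0(N')=3d-10$. As $N'$ has rank $d-1$, we must have $d=5$. Then $h^0(N_\Pi)=5$, and $F$ is smooth of dimension $5$ at $\Pi$.

The hyperplane $W_\Pi\subset(S_\Pi)_2$ defines a symmetric bilinear form on $(S_\Pi)_1$. If $z\neq0$ is in its kernel, the partial derivatives of $f$ span only a pencil on the line $\{z=0\}\subset\Pi$; that is, this line is of the second type. Such lines form a family of dimension $\le4$ (\cite[Corollary 7.6]{CG}). Each lies in finitely many planes with $d=5$, because $H^0(N_\Pi(-1))=0$ for these. So the form is nondegenerate for our general $\Pi$.

Thus $S_\Pi/(W_\Pi)$ is Gorenstein with Hilbert function $(1,3,1)$. By self-duality its minimal resolution is
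$$0\to S_\Pi(-5)\to S_\Pi(-3)^5\to S_\Pi(-2)^5\to S_\Pi.$$
Hence $N_\Pi$ is globally generated, and $q$ is smooth along $p^{-1}(\Pi)$, of relative dimension $1$. The last assertion follows, since $X$ contains no $\PP^4$.
\end{proof}

From now on, a \emph{general plane} is a general member of $F^\circ$. For three general planes, each meets the span of the other two in exactly one point.

\begin{lemma}\label{lem_rigid}
There is an integer $n\ge3$ such that general planes $\Pi_0,\dots,\Pi_n,A_1,\dots,A_n$ have the following property. Let $x_1,\dots,x_n,y_1,\dots,y_n\in S_1$. Assume that the $x_j$ have the same restriction to $\Pi_0$, and that $x_j-y_k$ vanishes at $A_k\cap\langle\Pi_0,\Pi_j\rangle$ for all $j,k$. Then some $x\in S_1$ agrees with $x_j$ on $\langle\Pi_0,\Pi_j\rangle$ and with $y_k$ on $A_k$, for all $j,k$.
\end{lemma}

\begin{proof}
The property says that a system of linear equations has the largest possible rank, so it is open and one example suffices. Fix $\Pi_0\in F^\circ$. As $\dim W_{\Pi_0}=5$, no $\PP^3\subset X$ contains $\Pi_0$. So the projection $X\setminus\Pi_0\to\PP^4$ is flat.

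A general hyperplane containing $\Pi_0$ is transverse to $X$, and the Gauss map of $X$ is finite. Hence the points of $X$ whose tangent hyperplane contains $\Pi_0$ form a set of dimension $\le3$, which contains $\Pi_0$. Let $D\subset F^\circ$ be the open set of planes avoiding it. For $\Pi\in D$, the three derivatives of $f$ along $\widehat\Pi_0$ have no common zero on $\Pi$, hence no linear syzygy. This means that the map from $D$ to the Grassmannian of planes of $\PP^4$ is unramified. We regard the members of $D$ as planes of $\PP^4$. The family $P_D=p^{-1}(D)$ is flat over $\PP^4$, of relative dimension $3$.

Let $I\subset P_D\times_{\PP^4}P_D$ be the open set where the two planes meet in a single point. It is isomorphic to a dense open subset of $D\times D$. Both projections $I\to P_D$ are flat, hence dominant. In particular a general member of $D$ meets three other general members in non-collinear points.

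Choose very general infinite sequences $(\Pi_j)_{j\ge1}$, $(A_k)_{k\ge1}$, each Zariski dense in $D$. Let $L_n$ be the space of collections of linear forms $x_j$ on $\Pi_j$ and $y_k$ on $A_k$, for $j,k\le n$, which agree at the points $\Pi_j\cap A_k\in\PP^4$. In the statement we may assume that the $x_j$ vanish on $\Pi_0$. So we have to show that, for large $n$, every element of $L_n$ comes from a linear form on $\PP^4$.

For $n\ge3$ the maps $L_{n+1}\to L_n$ are injective, so they are bijective for large $n$. An element of $L_n$ then extends to the infinite sequences. For general $\Pi\in D$, let $x(\Pi)$ be the linear form on $\Pi$ which agrees with $y_1,y_2,y_3$ at the three intersection points. Define $y(\Pi)$ similarly from $x_1,x_2,x_3$. Then $x(\Pi_j)=x_j$ and $y(A_k)=y_k$. By density, $x(\Pi)$ and $y(A)$ agree at $\Pi\cap A$ for general $(\Pi,A)$.

Consider the rational map
$$\rho:P_D\dashrightarrow\PP^5,\qquad(\Pi,[v])\longmapsto[v:x(\Pi)(v)].$$
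By the preceding agreement, $\rho\circ\mathrm{pr}_1$ is constant on the general fibers of $\mathrm{pr}_2:I\to P_D$, which have dimension $3$. So the closure $Y$ of the image of $\rho$ has dimension $\le4$. As it dominates $\PP^4$, it is a hypersurface. Through a general point of $Y$ passes a $3$-dimensional family of planes of $Y$. Since no surface contains a $3$-dimensional family of lines, these planes sweep out a fourfold. They lie in the tangent hyperplane at that point, so $Y$ is a hyperplane, that is, the graph of a linear form $x$ on $\PP^4$. This form restricts to every $x_j$, and therefore to every $y_k$.
\end{proof}

\subsection{Modules with a linear resolution}
Let $R=S/(f)$, and let $\cT$ be the quotient of the bounded derived category of finitely generated graded $R$-modules by the perfect complexes. We write $\sHom$ and $\sExt$ for morphisms in $\cT$. We use the following facts (\cite{Eis}, \cite{Buc}, \cite{Orl}).

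\smallskip
(T1) $\cT$ is equivalent to the homotopy category of graded matrix factorizations of $f$, and to the stable category of graded maximal Cohen--Macaulay modules. There is a natural isomorphism $\epsilon:E\to E(-3)[2]$.

(T2) If $\mathbb E$ is the periodic complex of free $R$-modules attached to $E$ and $N$ is a module, then $\sExt^n(E,N(j))=H^n(\Hom_R(\mathbb E,N)_j)$.

(T3) The Serre functor of $\cT$ is $(-5)[6]\simeq(1)[2]$. So $\sHom(E,E'(1))$ is dual to $\sExt^2(E',E)$, functorially in both variables.

(T4) In an algebraic family of matrix factorizations, the groups $\sExt^n$ are the cohomology groups of the fibers of a complex of vector bundles. Their vanishing is therefore an open condition. At a point where $\sExt^2$ vanishes, any class in $\sExt^1$ extends to a neighborhood, and so does its cone. The Koszul factorizations of the modules $S_\Pi$ form such a family, locally on any variety mapping to $F$.

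\smallskip
Call a graded $R$-module $M$ \emph{linear} if it has an $S$-free resolution with terms $U_i\otimes S(-i)$, $0\le i\le5$. It is then generated in degree $0$ and has depth $\ge3$. The module $S_\Pi$ is linear, with $U_i=\bigwedge^iK_\Pi$. Supports are taken in $\PP^7$.

\begin{lemma}\label{lem_linear}
Let $M,N$ be linear modules, let $n,j\in\Z$ and put $w=3n+2j$.

(i) $\sExt^n(M,N(j))$ vanishes if $w<0$, and equals $\Ext^n_R(M,N)_j$ if $n\ge w$. The space $\sHom(M,N(1))=\Ext^2_R(M,N)_{-2}$ embeds in $\Hom(U_2,N_0)\oplus\Hom(U_0,N_1)$, functorially in $N$.

(ii) If $M$ and $N$ have disjoint supports, then $\sHom(M,N(1))=0$ and $\sExt^2(M,N)=0$.

(iii) Let $\Pi,A$ be disjoint planes. If $w=3,4,5$ and $n\ge w$, then $\Ext^n_R(S_\Pi,S_A)_j$ has dimension $1,2,1$ respectively. Otherwise it vanishes. For $n=w$ it maps isomorphically to $\Ext^n_S(S_\Pi,S_A)_j$.
\end{lemma}

\begin{proof}
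The Shamash resolution of $M$ over $R$ (\cite[Section 7]{Eis}) has terms $\bigoplus_{k\ge0}U_{n-2k}\otimes R(-n-k)$, and the periodic complex is obtained by allowing all $k\in\Z$. So $\sExt^n(M,N(j))$ is the cohomology at the term
$$\bigoplus_{i\equiv n\ (2)}\Hom\big(U_i,N_{(w-i)/2}\big)$$
of a complex whose differential increases $w$ by $3$. The subcomplex $i\le n$ computes $\Ext^n_R(M,N)_j$. Only indices $0\le i\le w$ contribute, and (i) follows.

Filtering by $k$ gives spectral sequences which start with the groups $\Ext^i_S(M,N)_{(w-3i)/2}$. If the supports are disjoint, $\Ext^i_S(M,N)=0$ for $i\le2$ because $N$ has depth $\ge3$. With (T3) this proves (ii). For disjoint planes, the Koszul complex shows that $\Ext^i_S(S_\Pi,S_A)$ is concentrated in degree $-i$, with dimension $1,2,1$ for $i=3,4,5$, and vanishes for other $i$. So the only terms have $i=w\in\{3,4,5\}$, and no differential connects them. This is (iii).
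\end{proof}

We will use (i) and (ii) as follows. Let $N\to E\to H$ and $N'\to E'\to H'$ be exact triangles whose outer terms are iterated extensions of linear modules. Assume that the modules occurring in $N,N'$ have supports disjoint from those occurring in $H,H'$. Then $\sHom(N,H'(1))$, $\sHom(N[1],H'(1))$ and $\sHom(H,N'(1))$ vanish. So any morphism $E\to E'(1)$ extends uniquely to a morphism of triangles, and we get an injection
\begin{equation}\label{eq_inj}
\sHom(E,E'(1))\hookrightarrow\sHom(N,N'(1))\oplus\sHom(H,H'(1)).
\end{equation}

\begin{lemma}\label{lem_planes}
Let $A,B\subset X$ be arbitrary planes. Write a nonzero $\phi\in\sHom(S_A,S_B(1))$ as a pair $(\psi,x)\in\bigwedge^2(V/\widehat A)\oplus(S_B)_1$, as in Lemma \ref{lem_linear}(i). Then either $\psi$ is nonzero and decomposable, or $A=B$ and $\phi=x\cdot\id$. If $A=B\in F^\circ$, the second case holds.
\end{lemma}

\begin{proof}
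Write $f=\sum z_iq_i$, where $(z_i)$ is a basis of $K_A$. The differential of the periodic complex of $S_A$ is the sum of the Koszul differential and of the exterior product with $\sum z_i\otimes q_i$. So the cocycle conditions are, for all $b\in\widehat B$,
$$\psi\wedge\bar b=0,\qquad\iota_{\sum q_i(b)z_i}\psi=\pm x(b)\,\bar b,$$
where $\bar b$ is the image of $b$ in $V/\widehat A$. If $A\ne B$, the first shows that $\psi$ is decomposable, and the second that $\psi\neq0$. If $A=B$, then $\bar b=0$ and $\psi$ is killed by the forms $\sum q_i(b)z_i=df_b$. These span a subspace of $K_A$ of dimension $\dim W_A$. So $\psi$ lies in the exterior square of a space of dimension $5-\dim W_A\le2$, and this space is zero if $A\in F^\circ$.
\end{proof}

For disjoint planes $\Pi_0,\Pi_1$, the space $\sExt^1(S_{\Pi_1},S_{\Pi_0})$ has dimension $1$. Let $G=G(\Pi_0,\Pi_1)$ be defined by the non-split triangle
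$$S_{\Pi_0}\to G\to S_{\Pi_1}\to S_{\Pi_0}[1].$$
By (\ref{eq_inj}), a linear form vanishing on both planes acts as zero on $G$. These objects detect morphisms of degree one:

\begin{lemma}\label{lem_detect}
(i) Let $A\subset X$ be a plane disjoint from $\Pi_0$ and $\Pi_1$ which meets $\langle\Pi_0,\Pi_1\rangle$ in a single point $o$. There are classes $u\in\sExt^1(G,S_A)$ with nonzero restriction to $S_{\Pi_0}$. For such a class and $x\in S_1$, the equality $xu=0$ implies $x(o)=0$.

(ii) Let $A,B\subset X$ be arbitrary planes and $0\ne\phi\in\sHom(S_A,S_B(1))$. For general $\Pi_0,\Pi_1$, there is $u\in\sExt^1(G,S_A)$ with $\phi\circ u\ne0$.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lem_linear}, $G$ is the image of a complex of $R$-modules $\widetilde G$ sitting in a triangle
$$S_{\Pi_0}(-3)[2]\to\widetilde G\to S_{\Pi_1}\to S_{\Pi_0}(-3)[3]$$
which does not split over $S$. As $\Ext^6_R(S_{\Pi_1},S_A)_{-6}=0$, a generator of $\Ext^3_R(S_{\Pi_0},S_A)_{-3}$ lifts to a class $\tilde u\in\Ext^5_R(\widetilde G,S_A)_{-6}$. Its image in $\cT$ is a class $u$ as required. Any other one is a nonzero multiple of it plus a class coming from $S_{\Pi_1}$. The latter is killed by $S_1=K_{\Pi_1}+K_A$, so it is enough to treat this $u$.

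Since $\Ext^3_R(S_{\Pi_0},S_A)_{-2}=0$, the class $x\tilde u$ comes from
$$\Ext^5_R(S_{\Pi_1},S_A)_{-5}=\sExt^1(S_{\Pi_1},S_A(1)).$$
This group injects into $\sExt^1(G,S_A(1))$ by Lemma \ref{lem_linear}(ii). So $xu=0$ implies $x\tilde u=0$ over $R$, hence over $S$.

We now compute over $S$. Choose coordinates $y_1,y_2,y_3,z_1,z_2,z_3,v_1,v_2$ with $\Pi_0=\{z=v=0\}$ and $\Pi_1=\{y=v=0\}$, and put $\bar S=S/(v_1,v_2)$. Splicing the Koszul complexes of $z$ and $y$ gives a complex
$$\bar S(-6)\xrightarrow{z}\bar S(-5)^3\xrightarrow{z\wedge}\bar S(-4)^3\xrightarrow{(y_iz_j)}\bar S(-2)^3\xrightarrow{y\wedge}\bar S(-1)^3\xrightarrow{y}\bar S$$
whose only homology modules are $H_0=S_{\Pi_1}$ and $H_2=S_{\Pi_0}(-3)$. It does not split, since its $\Tor_2^S(-,\C)$ vanishes in degree $3$. So it is isomorphic to $\widetilde G$ over $S$.

The sequence $v_1,v_2$ is regular on $S_A$, with quotient the coordinate ring $\C[s]$ of $o$. Hence $\Ext^5_S(\widetilde G,S_A)$ is the middle cohomology of
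$$\C[s](4)^3\xrightarrow{\ s^2z(o)\,{}^t y(o)\ }\C[s](6)^3\xrightarrow{\ s\,z(o)\wedge\ }\C[s](7)^3.$$
The vectors $y(o)$ and $z(o)$ are nonzero, so this module is $\C[s]/(s^2)$, generated in degree $-6$. The image of $\tilde u$ is nonzero by Lemma \ref{lem_linear}(iii), hence is a generator. Thus $x\tilde u=0$ forces $x(o)=0$.

(ii) We use Lemma \ref{lem_planes}. Suppose first that $\phi=x\cdot\id$, and let $\ell=\{x=0\}\subset A$. A general $\Pi_0$ avoids $A$, and a general $\Pi_1$ avoids $A$ and $\langle\ell,\Pi_0\rangle\simeq\PP^4$. Then $\langle\Pi_0,\Pi_1\rangle$ misses $\ell$, and (i) applies.

Otherwise $\psi=e_1\wedge e_2\ne0$. Take $\Pi_0,\Pi_1$ disjoint from $B$ and from $\langle A,e_1,e_2\rangle\simeq\PP^4$. Then $\psi$ does not vanish on the line $\bigwedge^2(K_A\cap K_{\Pi_1})\subset\bigwedge^2K_A$. The morphism $\phi:S_A\to S_B(-2)[2]$ induces $\psi:\Tor^S_2(\C,S_A)\to\Tor^S_0(\C,S_B)$. By naturality with respect to $S_{\Pi_1}\to\C$, it induces a nonzero map
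$$\textstyle\bigwedge^2(K_A\cap K_{\Pi_1})=\Tor_2^S(S_{\Pi_1},S_A)_2\longrightarrow\Tor_0^S(S_{\Pi_1},S_B)_0.$$
By self-duality of the Koszul complex, this is the map $\Ext^3_S(S_{\Pi_1},S_A)_{-3}\to\Ext^5_S(S_{\Pi_1},S_B)_{-5}$ given by composition with $\phi$. By Lemma \ref{lem_linear}, $\phi$ is therefore nonzero on $\sExt^1(S_{\Pi_1},S_A)$. We conclude by pulling back to $G$, as $\sExt^1(S_{\Pi_1},S_B(1))$ injects into $\sExt^1(G,S_B(1))$.
\end{proof}

\subsection{Construction of the bundle}
Let $C\to F$, $c\mapsto\Pi_c$, be a morphism from a smooth projective curve, possibly disconnected. Let $Z\subset X$ be the union of the planes $\Pi_c$; it has dimension $\le3$. For a line bundle $\cL$ on $C$, put
$$M=\bigoplus_{j\ge0}H^0(C,\Sym^j\cV\otimes\cL).$$
Let $\mathcal K$ be the kernel of $S_1\otimes\cO_C\to\cV$. When $\cL$ is sufficiently ample, the bundles $\bigwedge^i\mathcal K\otimes\cL$ have no $H^1$. Taking sections in the Koszul resolution of $\Sym\,\cV$ then shows that $M$ is a linear module. The associated sheaf is the direct image of $p^*\cL$ from $P\times_FC$. It is supported on $Z$, and its $\ch_3$ is $P_*[C]$.

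\begin{lemma}\label{lem_scroll}
For $\cL$ sufficiently ample, there is $r\ge1$ with the following property. If $G_1,\dots,G_r$ are the objects attached to $r$ general pairs of planes, there are classes $u_i\in\sExt^1(G_i,M)$ such that $0$ is the only $\phi\in\sHom(M,M(1))$ with $\phi\circ u_i=0$ for all $i$.
\end{lemma}

\begin{proof}
Choose one point $c$ on each component of $C$, and let $N_1$ be the direct sum of the corresponding modules $S_{\Pi_c}$. Let $\mathcal G$ be a finite set of objects $G(\Pi_0,\Pi_1)$, with planes in $F^\circ$ disjoint from $Z$. Define $Q$ by the triangle
$$Q\to N_1\to\bigoplus_{G\in\mathcal G}\sExt^1(N_1,G)^*\otimes G[1].$$
Let $N$ be a linear module supported on $Z$. As $\sExt^2(G,N)=0$, the group $\sExt^2(Q,N)$ is the cokernel of the composition map
$$\bigoplus_{G\in\mathcal G}\sExt^1(G,N)\otimes\sExt^1(N_1,G)\to\sExt^2(N_1,N).$$
By (T3), it is dual to
\begin{equation}\label{eq_undetected}
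\{\phi\in\sHom(N,N_1(1)):\ \phi\circ u=0\text{ for all }G\in\mathcal G,\ u\in\sExt^1(G,N)\}.
\end{equation}
For each $c\in C$, Lemma \ref{lem_detect}(ii) provides a set $\mathcal G$ for which (\ref{eq_undetected}) vanishes when $N=S_{\Pi_c}$. This condition is open in $c$ and persists when $\mathcal G$ is enlarged. So one set $\mathcal G$ works for all $c$, and we fix it.

Let $\mathbf Q$ be the periodic complex of $Q$. By (T2), the complex of vector bundles $\Hom_R(\mathbf Q,\Sym\,\cV)_0$ on $C$ is exact in degree $2$. For $\cL$ sufficiently ample, it remains so after twisting by $\cL$ and taking sections. This says that $\sExt^2(Q,M)=0$, so (\ref{eq_undetected}) vanishes for $N=M$.

Let $(G_i,u_i)_{1\le i\le r}$ run through the objects $G\in\mathcal G$ and bases of the spaces $\sExt^1(G,M)$. Form the extension $M\to M'\to\bigoplus G_i$ with class $(u_i)$. For a linear module $N$ supported on $Z$, Lemma \ref{lem_linear}(ii) gives
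$$\sHom(M',N(1))=\{\phi\in\sHom(M,N(1)):\ \phi\circ u_i=0\text{ for all }i\}.$$
This vanishes for $N=N_1$. By (T4), it vanishes for $N=S_{\Pi_c}$ for all but finitely many $c$. An element of $M$ is determined by its images under the evaluation maps $M\to S_{\Pi_c}$ at these points. So the embedding of Lemma \ref{lem_linear}(i) yields $\sHom(M',M(1))=0$.

Finally, let the $r$ pairs of planes move independently. By Lemma \ref{lem_linear}(ii) and (T4), the objects $G_i$, the classes $u_i$ and $M'$ extend to a Zariski neighborhood in $(F^\circ)^{2r}$, and $\sHom(M',M(1))$ still vanishes there after shrinking.
\end{proof}

\begin{proposition}\label{prop_simple}
For $\cL$ sufficiently ample, there is an object $E\in\cT$, which is an iterated extension of $M$ and of finitely many modules $S_\Pi$, such that $\sHom(E,E(1))=S_1\cdot\id_E$.
\end{proposition}

\begin{proof}
Take $n$ and $r$ as in Lemmas \ref{lem_rigid} and \ref{lem_scroll}. Choose general planes $\Pi^i_j$ ($1\le i\le r$, $0\le j\le n$) and $A_k$ ($1\le k\le n$). They are disjoint from each other and from $Z$. Let $H_i$ be an extension
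$$S_{\Pi^i_0}\to H_i\to\bigoplus_{j=1}^nS_{\Pi^i_j}$$
all of whose $n$ components are nonzero. It receives natural morphisms $\iota^i_j:G^i_j=G(\Pi^i_0,\Pi^i_j)\to H_i$. Let $u_i\in\sExt^1(G^i_1,M)$ be given by Lemma \ref{lem_scroll}. Put
$$N=M\oplus\bigoplus_kS_{A_k},\qquad H=\bigoplus_iH_i.$$
By the vanishing of $\sExt^2$ in Lemma \ref{lem_linear}(ii), there is $u\in\sExt^1(H,N)$ with two properties. Its component in $\sExt^1(H_i,M)$ restricts to $u_i$ on $G^i_1$, and its component in $\sExt^1(H_i,S_{A_k})$ is nonzero on $S_{\Pi^i_0}$. Let $N\to E\to H$ be the extension with class $u$.

By (\ref{eq_inj}), a morphism $\Phi:E\to E(1)$ is determined by the induced morphisms $\phi:N\to N(1)$ and $\chi:H\to H(1)$, which satisfy $\phi\circ u=u\circ\chi$. By Lemmas \ref{lem_linear}(ii) and \ref{lem_planes}, $\phi$ is the direct sum of a morphism $\phi_M:M\to M(1)$ and of linear forms $y_k$ acting on the $S_{A_k}$. Likewise $\chi=\bigoplus\chi_i$, and $\chi_i$ is determined by one linear form on each plane $\Pi^i_j$. For $j\geq1$, choose $x^i_j\in S_1$ restricting to these forms on $\Pi^i_0$ and $\Pi^i_j$. By (\ref{eq_inj}) we have $\chi_i\circ\iota^i_j=x^i_j\,\iota^i_j$, so that
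\begin{equation}\label{eq_compat}
(\phi-x^i_j)\circ u\circ\iota^i_j=0.
\end{equation}

By Lemma \ref{lem_detect}(i), the component of (\ref{eq_compat}) in $S_{A_k}$ shows that $y_k-x^i_j$ vanishes at $A_k\cap\langle\Pi^i_0,\Pi^i_j\rangle$. For each $i$, Lemma \ref{lem_rigid} gives $x\in S_1$ which agrees with $y_k$ on $A_k$ and with $x^i_j$ on $\langle\Pi^i_0,\Pi^i_j\rangle$. As the $A_k$ span $\PP^7$, the form $x$ does not depend on $i$. Thus $\chi=x\cdot\id$.

For $j=1$, the component of (\ref{eq_compat}) in $M$ now reads $(\phi_M-x)\circ u_i=0$. By Lemma \ref{lem_scroll}, $\phi_M=x\cdot\id$. Hence $\phi=x\cdot\id$ and $\Phi=x\cdot\id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_semireg}]
By Lemma \ref{lem_effective} we may assume $\alpha=P_*[C]$. Represent the object $E$ of Proposition \ref{prop_simple} by a maximal Cohen--Macaulay module, and let $\cE$ be the associated vector bundle on $X$. In $K_0(X)$, it differs from the sheaf associated with $M$ by classes of planes and of line bundles. So $\ch_3(\cE)-\alpha\in\Q h^3$.

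The bundle $\cE$ has no intermediate cohomology, and its module of twisted sections is $E$. Hence
$$\Ext^4_X(\cE,\cE\otimes\omega_X)=\Ext^4_R(E,E)_{-5}=\sExt^4(E,E(-5))=\epsilon^2\cdot\sHom(E,E(1))=S_1\cdot\epsilon^2.$$
Here $\epsilon\in\Ext^2_X(\cE,\cE(-3))$ is the class of the two-term complex $Li^*i_*\cE$, where $i:X\hookrightarrow\PP^7$. By \cite[Theorem 3.2]{KM}, this class is, up to sign, the contraction of the Atiyah class $\mathrm{At}(\cE)\in\Ext^1_X(\cE,\cE\otimes\Omega_X)$ with the class $\kappa\in H^1(X,T_X(-3))$ of the normal bundle sequence.

We show that the component
$$\Ext^2_X(\cE,\cE)\to H^4(X,\Omega^2_X),\qquad\xi\mapsto\tfrac12\mathrm{Tr}(\mathrm{At}(\cE)^2\circ\xi)$$
of the semiregularity map is injective. As $\kappa$ has odd degree, $\kappa\otimes\kappa$ lies in $H^2(X,\bigwedge^2T_X(-6))$. If $\xi$ is in the kernel, contraction with $x\,\kappa\otimes\kappa$ therefore gives $\mathrm{Tr}(x\epsilon^2\circ\xi)=0$ in $H^6(X,\omega_X)$, for all $x\in S_1$. So $\xi$ is orthogonal to $\Ext^4_X(\cE,\cE\otimes\omega_X)$, and $\xi=0$ by Serre duality.
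\end{proof}

\section{Hodge loci}

Let $\mathcal U$ be the universal cover of the space of equations $f\in S_3$ of smooth cubics. We identify all the groups $H^6(X_t,\Z)$, $t\in\mathcal U$, with one lattice $H_\Z$, and write $H^0_\R$ for the space of real primitive classes. For a real class $\lambda$, let $\NL(\lambda)\subset\mathcal U$ be the locus where $\lambda$ has type $(3,3)$. It depends only on the line spanned by the primitive part of $\lambda$. It is locally defined by $8$ holomorphic equations which are linear in $\lambda$, so its components have codimension $\le8$. Analytic subsets and submanifolds of $\mathcal U$ are only assumed to be locally closed.

\subsection{Algebraicity along a Hodge locus}
Our first goal is the following variational statement:

\begin{proposition}\label{prop_var}
(i) On every smooth cubic sixfold, four times a Hodge class is algebraic.

(ii) Let $\alpha\in H_\Z$ and let $T\subset\NL(\alpha)$ be an irreducible analytic subset. If $\alpha$ is algebraic at one point of $T$, it is algebraic at every point of $T$.
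\end{proposition}

We use the semiregularity theorem in this form: in a smooth projective family over a smooth base, a semiregular vector bundle on one fiber, whose Chern character remains of Hodge type, extends over a neighborhood of that fiber (\cite[Theorem 5.1 and its proof]{BF}; see also \cite[Section 4]{Per26}).

\begin{lemma}\label{lem_spread}
Let $T\subset\NL(\alpha)$ be an irreducible analytic subset. If $\alpha\in\Sc(X_t)$ for some $t\in T$, then $\alpha$ is algebraic at every point of $T$.
\end{lemma}

\begin{proof}
Replace $T$ by a resolution, which is a connected manifold. The Chern character of the bundle given by Theorem \ref{thm_semireg} is the sum of $\alpha$ and a polynomial in $h$. So this bundle deforms over a neighborhood of $t$, and $\alpha$ is algebraic there by Lemma \ref{lem_K}(ii). By properness of relative Chow varieties, the set of points where $\alpha$ is algebraic is a countable union of closed analytic subsets. By Baire's theorem, one of them is $T$.
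\end{proof}

Let $J$ be the Jacobian ring of $X_t$, so that $\dim J_k=\binom8k$. By Griffiths' theory (\cite[Chapters 5 and 6]{VoiBook}), $H^{3,3}_{\rm prim}(X_t)=J_4$ and $H^{2,4}(X_t)=J_7$. If $\lambda\in H^0_\R$ and $t\in\NL(\lambda)$, the differential at $t$ of the equations of $\NL(\lambda)$ is, up to a nonzero constant,
$$S_3\longrightarrow J_3\xrightarrow{\ \lambda\ }J_7.$$
We say that $\lambda$ is \emph{transverse at $t$} to a submanifold $T\ni t$ if this map is surjective on the tangent space of $T$. In that case, by the implicit function theorem, $\NL(\lambda')$ meets any prescribed neighborhood of $t$ in $T$ for all $\lambda'\in H^0_\R$ close enough to $\lambda$.

\begin{lemma}\label{lem_green}
Let $T\subset\mathcal U$ be a submanifold of codimension $a$ and $t\in T$. Let $L$ be a subspace of codimension $b$ of the space of real primitive classes of type $(3,3)$ at $t$. If $a+b\le27$, the classes transverse to $T$ at $t$ form a dense open subset of $L$.
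\end{lemma}

\begin{proof}
Let $K\subset J_5$ be the orthogonal of the image in $J_3$ of the tangent space of $T$; we have $\dim K\le a$. By Macaulay duality, $\lambda$ fails to be transverse exactly when $x\lambda\in K$ for some nonzero $x\in J_1$. The ring $J/(x)$ is a quotient of a complete intersection of $7$ quadrics in $7$ variables. So $x:J_4\to J_5$ has rank at least $56-\binom75=35$. For fixed $x$, the condition $x\lambda\in K$ thus has codimension at least $35-a-b\ge8$ in $L_\C$. As $x$ varies in $\PP^7$, the non-transverse classes form a proper algebraic subset of $L_\C$.
\end{proof}

Let $m\ge1$ and let $\bar\alpha\subset H_\Z$ be a coset of $mH_\Z$. The real multiples of the primitive parts of the elements of $\bar\alpha$ are dense in $H^0_\R$. Applying Lemma \ref{lem_green} with $b=0$ at smooth points, we obtain:

\begin{corollary}\label{cor_dense}
Let $T\subset\mathcal U$ be an irreducible analytic subset of codimension $\le27$. The points of $T$ at which $\bar\alpha$ contains a Hodge class are dense in $T$.
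\end{corollary}

\begin{proof}[Proof of Proposition \ref{prop_var}]
(i) Let $T$ be a component of $\NL(\alpha)$. By Corollary \ref{cor_dense} with $m=3$, some $X_t$ with $t\in T$ carries a Hodge class of degree prime to $3$. By Corollary \ref{cor_scroll}(ii), $4\alpha\in\Sc(X_t)$. By Lemma \ref{lem_spread}, $4\alpha$ is algebraic along $T$.

(ii) By Corollary \ref{cor_scroll}(iii) and Lemma \ref{lem_spread}, $3\alpha$ is algebraic along $T$. So is $4\alpha$, by (i).
\end{proof}

\subsection{Chains of Hodge loci}
Fix a coset $\bar\alpha$ of $4H_\Z$. By Proposition \ref{prop_var}(i), at a given point of $\mathcal U$ the Hodge classes in $\bar\alpha$ are either all algebraic or all non-algebraic. Accordingly, the dense set of points where $\bar\alpha$ contains a Hodge class is a disjoint union $\Sigma^+\sqcup\Sigma^-$, with $\Sigma^+$ corresponding to the algebraic case. By Proposition \ref{prop_var}(ii), an irreducible analytic subset of $\NL(\alpha)$, for $\alpha\in\bar\alpha$, lies in one of these two sets.

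\begin{proposition}\label{prop_chain}
One of the sets $\Sigma^+$, $\Sigma^-$ is empty.
\end{proposition}

\begin{proof}
Otherwise, as $\mathcal U$ is connected, some point $t$ is a limit both of points $t_k^+\in\Sigma^+$ and of points $t_k^-\in\Sigma^-$. Moving these slightly inside components of Hodge loci, we may assume that $t_k^\pm$ lies on a submanifold $T_k^\pm\subset\Sigma^\pm$ of codimension $\le8$.

Being of type $(3,3)$ at a point imposes $16$ real linear conditions on $H^0_\R\simeq\R^{86}$. So there is a subspace $L_k\subset H^0_\R$ of dimension $54$ whose elements have type $(3,3)$ at both $t_k^+$ and $t_k^-$. After passing to a subsequence, $L_k$ converges to a subspace $L$ of classes of type $(3,3)$ at $t$. For each of these subspaces, $b=70-54=16$ in Lemma \ref{lem_green}.

By that lemma, some $\lambda_\infty\in L$ is transverse to $\mathcal U$ at $t$. The implicit function theorem gives open neighborhoods $W$ of $t$ and $\Omega\subset H^0_\R$ of $\lambda_\infty$ such that, for all $\lambda\in\Omega$, the set $\NL(\lambda)\cap W$ is a graph over a polydisc. In particular it is irreducible.

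Take $k$ so large that $t_k^\pm\in W$ and $L_k$ meets $\Omega$. As $8+16\le27$, there is $\lambda\in L_k\cap\Omega$ which is transverse to $T_k^+$ at $t_k^+$ and to $T_k^-$ at $t_k^-$. For all $\lambda'$ near $\lambda$, the set $\NL(\lambda')\cap W$ is then irreducible and meets both $T_k^+$ and $T_k^-$. We can choose $\lambda'$ proportional to the primitive part of an element of $\bar\alpha$. Then $\NL(\lambda')\cap W$ lies in one of $\Sigma^+$, $\Sigma^-$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\Gamma\subset H_\Z/4H_\Z$ be the set of cosets for which $\Sigma^+\neq\emptyset$. By Proposition \ref{prop_chain}, every Hodge class belonging to such a coset is algebraic. So we have to show that $\Gamma=H_\Z/4H_\Z$.

Given two elements of $\Gamma$, two applications of Corollary \ref{cor_dense} give a point where both contain Hodge classes. These classes are algebraic, and so is their sum. Hence $\Gamma$ is a subgroup. It is stable under monodromy by definition.

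The Fermat cubic contains two disjoint linear spaces $\Lambda,\Lambda'$ of dimension $3$, and $[\Lambda]\in\Gamma$. The normal bundle of $\Lambda$ has Chern class $(1+h)^4/(1+3h)$, so
$$\langle[\Lambda],[\Lambda]-[\Lambda']\rangle=\langle[\Lambda],[\Lambda]\rangle=-5.$$
The vanishing cycles generate the primitive lattice and are conjugate up to sign under monodromy (\cite[Chapters 2 and 3]{VoiBook}). As $[\Lambda]-[\Lambda']$ is primitive, some vanishing cycle $\delta$ has odd intersection with $[\Lambda]$. By the Picard--Lefschetz formula, $\langle[\Lambda],\delta\rangle\delta\in\Gamma$, hence $\delta\in\Gamma$. So $\Gamma$ contains all primitive classes. Together with $[\Lambda]$, which has degree $1$, they generate $H_\Z$.
\end{proof}

\subsection{Applications to rationality questions}

\begin{proof}[Proof of Corollary \ref{cor_rat}]
Projection from $\Lambda$ makes the blow-up of $X$ along $\Lambda$ a fibration in quadric threefolds over $\PP^3$. Its generic fiber is smooth, and the image in $X$ of a general fiber has class $h^3-[\Lambda]$. By Theorem \ref{thm_main}, the given Hodge class is algebraic. Its pull-back therefore cuts a zero-cycle of odd degree on the generic fiber. By Springer's theorem this quadric has a rational point, so $X$ is rational.

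The smooth cubics containing $\Lambda$ form an open subset of a linear subspace of codimension $20$ in $S_3$. One of them contains a $\PP^3$ disjoint from $\Lambda$. By parallel transport, each of them has an integral class whose intersection with $h^3-[\Lambda]$ is $1$. Density follows from Corollary \ref{cor_dense} with $m=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_ch0}]
Let $\beta_1,\beta_2$ be the two classes, $K=\C(X)$, $\eta\in X(K)$ the generic point and $o\in X(\C)$. We must show that $\eta=o$ in $\CH_0(X_K)$. As $X$ has a unirational parametrization of degree $2$ (\cite[Appendix B]{CG}), we have $2(\eta-o)=0$. It remains to kill $\eta-o$ by an odd integer. As in \cite{Voi17}, we use secant lines.

Over $\widetilde{X\times X}$, consider the $\PP^1$-bundle of secant lines, with hyperplane class $\zeta$. The pull-back of $X$ to this bundle is the sum of the two tautological sections and of a residual divisor $\mathcal R$. There are three morphisms $r_1,r_2,r_3:\mathcal R\to X$, and for every point $z$ of $\mathcal R$ over any field extension of $\C$,
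\begin{equation}\label{eq_three}
r_1(z)+r_2(z)+r_3(z)=h^6\quad\text{in }\CH_0.
\end{equation}
In the notation of Lemma \ref{lem_numbers}, modulo $(h_1,h_2)$ each section has class $\zeta-l$. So $[\mathcal R]\equiv\zeta+2l$ and $\zeta^2\equiv l\zeta$. By (\ref{eq_l6}),
\begin{equation}\label{eq_degree}
r_{3*}(r_1^*\beta_1\cdot r_2^*\beta_2)=-\langle\beta_1,\beta_2\rangle[X].
\end{equation}

By Theorems \ref{thm_main} and \ref{thm_intro_scroll}, $3\beta_i\in\Sc(X)$. The class $h^3$ is represented by a cubic threefold with a double point, which is rational. So $3\beta_i$ is an integral combination of images of smooth projective threefolds $Y$, each birational to a product $C\times\PP^2$ with $C$ a smooth projective curve. Every rational map from $X$ to the Jacobian of $C$ is constant. Hence $\CH_0(Y_K)=\mathrm{Pic}(C_K)$ is generated by points defined over $\C$.

Pull back the products $Y\times Y'$ of these threefolds along $(r_1,r_2)$, as refined cycles on $\mathcal R\times_{X\times X}(Y\times Y')$, and restrict to the generic fiber of $r_3$. We get a zero-cycle $z$ on $\mathcal R_K$ such that $r_{1*}z$ and $r_{2*}z$ come from the threefolds $Y_K$, hence are multiples of $o$. By (\ref{eq_degree}), $r_{3*}z=-9\langle\beta_1,\beta_2\rangle\eta$. Now (\ref{eq_three}) gives $9\langle\beta_1,\beta_2\rangle(\eta-o)=0$, as required.

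As the primitive lattice has odd discriminant, it contains classes $\gamma_1,\gamma_2$ with odd intersection. Applying Corollary \ref{cor_dense} twice, we find a dense set of points carrying Hodge classes $\alpha_i\equiv\gamma_i$ modulo $2$. At these points the primitive Hodge classes $3\alpha_i-(\deg\alpha_i)h^3$ have odd intersection.
\end{proof}

\end{document}
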